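\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\n}{\mathfrak{n}}
\renewcommand{\c}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\numberwithin{equation}{section}

\begin{document}

\title{Minimizing clusters of any number of large bubbles\\ in the hyperbolic plane are triangulated polygons}
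\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the $k$-bubble isoperimetric problem in $\HH^2$ for every $k$, provided that all prescribed areas are at least $C_0k^2$, where $C_0$ is a universal constant. Every minimizer belongs to an explicit finite list of clusters, indexed by the triangulations of a $k$-gon. In particular, in this range all bubbles are connected, there are no empty chambers, and the isoperimetric profile is concave. For equal areas the minimizer is unique. It is the fan, in which one bubble touches all of the others, with the single exception of $k=6$, when it is a cluster with threefold symmetry. No connectedness or symmetry is assumed of the competitors. The proof combines an integral-geometric estimate on the pressures with a formula which reduces the perimeter of a cluster of large bubbles to a weighted count of its vertices.
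\end{abstract}

\section{Introduction}

Let $\HH^2$ be the hyperbolic plane of curvature $-1$, and write $|U|$ and $P(U)$ for the area and perimeter of a Borel set $U\subset\HH^2$. A $k$-cluster $\Omega=(\Omega_1,\ldots,\Omega_k)$ consists of $k$ pairwise disjoint sets of finite area and perimeter, called bubbles. The rest of the plane is the exterior $\Omega_0$. Neither the bubbles nor the exterior need be connected, and a bounded component of $\Omega_0$ is called an empty chamber. The total perimeter of $\Omega$ and the isoperimetric profile are
\[
A(\Omega):=\frac12\sum_{i=0}^kP(\Omega_i),\qquad I(v):=\inf\{A(\Omega): |\Omega_i|=v_i,\ i=1,\ldots,k\},
\]
where $v\in(0,\infty)^k$. The $k$-bubble problem asks for the clusters which attain this infimum. It is posed in the same way on each of the model spaces $\R^n$, $\S^n$ and $\HH^n$.

For $k\le n+1$ there is a natural candidate, Sullivan's standard bubble \cite[Problem 2]{SM}. In dimension two, its minimality was proved for $k=2$ in \cite{Foisy,Masters,CF} on $\R^2$, $\S^2$ and $\HH^2$ respectively, and for $k=3$ by Wichiramala \cite{Wich} on $\R^2$ and by Lawlor \cite{Lawlor} on $\S^2$. The double bubble theorem in $\R^3$ is due to Hutchings--Morgan--Ritor\'e--Ros \cite{HMRR}. Milman and Neeman \cite{MN,MN5} treated $k\le \min(5,n)$ on $\R^n$ and $\S^n$ (without uniqueness on $\R^n$ when $k=5$). Milman and Xu \cite{MX} established the stability of the standard bubbles, and of many other partitions, on all three model spaces of dimension $n\ge3$. Recent preprints of Wang \cite{Wang1,Wang3}, Lu--Wang--Xia--Zhang \cite{LWXZ} and Z.-F.~Xu \cite{Xu} settle the whole range $k\le n+1$ on $\R^n$ and $\S^n$. Wang has also treated the double bubble in $\HH^n$ \cite{Wang1} and the triple bubble in $\HH^2$ \cite{Wang2}.

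For $k>n+1$ there is no standard bubble, and the combinatorial type of a minimizer is part of the problem. It is not known in general whether the bubbles of a minimizer are connected, or whether it can have empty chambers, even in $\R^2$ (see \cite{SM}). Minimizers have been identified in isolated cases, notably four equal areas in $\R^2$ by Paolini, Tamagnini and Tortorelli \cite{PT1,PT2}, and the partition of $\S^2$ into twelve equal areas by Hales \cite{Hales}. We are not aware of a previous determination, on any of the three model spaces, of the minimizing cluster of $k$ equal bubbles for all values of $k$.

\subsection{Main results}

By a triangulation $\T$ we mean a triangulation by diagonals of a $k$-gon, $k\ge3$, whose vertices are labelled by $1,\ldots,k$ in any order. The degree $d_i$ of the vertex $i$ is the number of sides and diagonals which contain it.

To each $\T$ and each vector $v$ of sufficiently large areas we associate in Section \ref{sec:polygonal} a \emph{polygonal cluster} $\Omega(\T,v)$ with areas $v$. It is a union of $k$ discs, centered at the vertices of a convex hyperbolic polygon. Whenever $ij$ is a side or a diagonal of $\T$, the corresponding circles cross at $60^\circ$, and the bubbles $i$ and $j$ are separated by one arc of constant curvature. No other pairs of bubbles touch, and each bubble meets the exterior along one circular arc. For $k=3$ this is the standard triple bubble. We set $I_\T(v):=A(\Omega(\T,v))$.

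The following constants appear in the answer:
\begin{gather*}
\alpha:=\frac\pi3+\log(2+\sqrt3)\simeq2.364,\qquad \beta:=\frac32\log3\simeq1.648,\\
E_k:=2\pi+k\alpha+(k-2)\beta,\qquad \gamma_i:=\frac{5\pi}3+2\sqrt3-2+\Big(2-\frac\pi3\Big)d_i .
\end{gather*}
Throughout, $c$, $C$ and the constants implicit in $O(\cdot)$ are universal. In particular they do not depend on $k$.

\begin{thm}[Large minimizing clusters are polygonal]\label{thm:main}
There is a universal constant $C_0$ with the following property. Let $k\ge3$, and let $v\in(0,\infty)^k$ satisfy $V:=\min_iv_i\ge C_0k^2$. Then every minimizing $k$-cluster in $\HH^2$ with areas $v$ is isometric to $\Omega(\T,v)$ for some triangulation $\T$. Hence $I(v)=\min_\T I_\T(v)$. Moreover, each $I_\T$ is concave on $[C_0k^2,\infty)^k$, and
\begin{equation}\label{eq:IT}
I_\T(v)=E_k+\sum_{i=1}^k\Big(\sqrt{(v_i+\gamma_i)^2-4\pi^2}-\gamma_i\Big)+O\big(k/V^4\big).
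\end{equation}
\end{thm}

Since $\sum_id_i=4k-6$, we immediately obtain:

\begin{corollary}\label{cor:main}
If $V\ge C_0k^2$, then all bubbles of a minimizer are connected and simply connected, each of them touches the exterior, and there are no empty chambers. The profile is concave on $[C_0k^2,\infty)^k$, and satisfies there
\begin{equation}\label{eq:I}
I(v)=\sum_{i=1}^k v_i+E_k-2\pi^2\sum_{i=1}^k\frac1{v_i}+O\big(k/V^2\big).
\end{equation}
\end{corollary}

The terms displayed in (\ref{eq:I}) are the same for all triangulations, and the optimal one is selected at higher order. For equal areas we carry out this selection. A \emph{fan} is a triangulation all of whose diagonals share a vertex. The \emph{sun} is the triangulation of the hexagon whose three diagonals form a triangle.

\begin{thm}[Equal areas]\label{thm:equal}
There is a universal constant $C_1$ such that for all $k\ge3$ and $a\ge C_1k^2$, the minimizing cluster of $k$ bubbles of area $a$ in $\HH^2$ is unique, up to isometries and permutations of the bubbles. It is the polygonal cluster of the fan if $k\ne6$, and that of the sun if $k=6$.
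\end{thm}

\begin{remark}
These results are limited to dimension two and to large areas. We do not settle Sullivan's conjecture in $\HH^n$ for $n\geq3$, nor the connectedness problem for arbitrary areas. We also do not know the optimal order of the threshold $C_0k^2$, but Proposition \ref{prop:wheel} shows that (\ref{eq:I}) requires a threshold which is at least linear in $k$.
\end{remark}

The proof rests on two ingredients, which we now describe.

\subsection{The pressure of a large bubble}

A minimizer is a network of arcs of constant curvature, governed by one pressure $\kappa_i$ for each bubble. A large disc has pressure close to $1$. We show that the same is true of every large bubble in a minimizing cluster, namely that $|\kappa_i-1|\le(12\pi k/v_i)^2$, before anything is known about the topology of the cluster.

The lower bound comes from Crofton's formula. The perimeter of a minimizer exceeds its area by at most $2\pi k$, and so most geodesics which meet it cross it exactly twice. Both crossings then lie on one curve of curvature $\kappa_i$, and this restricts the angle of crossing unless $\kappa_i\ge1$.

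Once all pressures are nearly equal, area can be transferred between bubbles at almost no cost. Erasing a wall, a classical move in the subject (see e.g.~\cite{Foisy,Cox}), then rules out empty chambers and small components.

\subsection{The cost of a vertex}

When all components are large, each of them touches the exterior. The geometry near a triple point is then determined by the adjacent pressures, and is close to that of two or three horodiscs. With the help of the Gauss--Bonnet formula, this yields
\[
A(\Omega)\ge \sum_iv_i+2\pi+\alpha\, n_\out+\beta\, n_\inn-(\text{a small error}),
\]
where $n_\out$ and $n_\inn$ count the triple points which do and do not touch the exterior. By Euler's formula and the inequality $\alpha>\beta$, the right-hand side is smallest exactly for triangulated $k$-gons.

Both ingredients use the fact that the curves carrying the edges of a planar equilibrium cluster are level sets of differences of functions attached to its faces. In the Euclidean plane this goes back to Moukarzel \cite{Mouk} (see also Eppstein \cite{Epp}). We express it using the quasi-centers of \cite{MN}, in the hyperbolic form given in \cite{MX}.

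\medskip

Section \ref{sec:prelim} collects the background that we need. The pressure estimate is proved in Section \ref{sec:pressure}, and is used in Section \ref{sec:faces} to show that all components are large. Section \ref{sec:vertex} describes the geometry at a vertex, and Section \ref{sec:polygonal} constructs the polygonal clusters. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:equal} in Section \ref{sec:equal}.

\section{Preliminaries}\label{sec:prelim}

We assume throughout that $k\ge3$, and abbreviate $\bar v:=\sum_iv_i$.

\subsection{Curves of constant curvature and quasi-centers}

We realize $\HH^2$ as the future sheet of $\{\scalar{x,x}=-1\}$ in Minkowski space $\R^{2,1}$. Along a curve with constant curvature $\kappa$ with respect to its unit normal $\n$, the \emph{quasi-center} $\c:=\n-\kappa x$ is constant, and $\scalar{\c,\c}=1-\kappa^2$. The function $f(x):=\scalar{\c,x}-\kappa$ vanishes on the curve, and its gradient there is $\n$. The full zero set of $f$ in $\HH^2$ is a connected complete curve of curvature $\kappa$. It is closed if and only if $|\kappa|>1$, in which case its length is $2\pi/s$, where
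\[
s:=\sqrt{\kappa^2-1}.
\]
If $\kappa>1$, it is the circle of radius $R$ about the point $-\c/s$, where $\cosh R=\kappa/s$.

\subsection{Minimizing clusters}

\begin{definition}[Equilibrium cluster]
A bounded cluster is an equilibrium cluster with pressures $\kappa=(\kappa_1,\ldots,\kappa_k)$ if its boundary $\Sigma$ is a finite connected graph with the following properties. The edges meet in threes at angles of $120^\circ$. Each edge separates $\Omega_i$ from $\Omega_j$ for some $i\ne j$, and has constant curvature $\kappa_i-\kappa_j$ with respect to the outer normal of $\Omega_i$, where $\kappa_0:=0$.
\end{definition}

We use the following known facts.

\begin{thm}\label{thm:known}
For every $v\in(0,\infty)^k$ there is a minimizing cluster in $\HH^2$ with areas $v$. After modification on a null set, every minimizer is an equilibrium cluster. The profile $I$ is continuous.
\end{thm}

For existence, boundedness and regularity see \cite{Morgan} and \cite[Section 2]{MN}. The connectedness of $\Sigma$ is \cite[Theorem 1.1]{MNconn}, and the continuity of $I$ is proved in \cite{Resende}.

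Under a smooth deformation of an equilibrium cluster, the first variations of perimeter and of the areas are related by
\begin{equation}\label{eq:firstvar}
\delta A=\sum_i\kappa_i\,\delta v_i .
\end{equation}
The areas can be varied independently by moving the edges. Consequently, a minimizer with areas $v$ and pressures $\kappa$ gives
\begin{equation}\label{eq:support}
I(v+w)\le I(v)+\kappa\cdot w+o(|w|)\qquad\text{as }w\to0.
\end{equation}

\subsection{Faces and their Voronoi parameters}

Let $\Omega$ be an equilibrium cluster. The components of $\HH^2\setminus\Sigma$ are called \emph{faces}, and the unbounded one is denoted by $F_\infty$. A face $F\subset\Omega_i$ has label $i$ and pressure $\kappa_F:=\kappa_i$. Since $\Sigma$ is connected and trivalent, and no edge has the same face on both sides, every face is bounded by a simple closed curve.

An edge or a vertex is \emph{outer} if it lies on $\partial F_\infty$, and \emph{inner} otherwise. Thus an outer vertex carries two outer edges and one inner edge. Let $n_\out$ and $n_\inn$ be the numbers of outer and inner vertices, and note that $n_\out$ is also the number of outer edges. If there are $N$ bounded faces, Euler's formula gives
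\begin{equation}\label{eq:Euler}
n_\out+n_\inn=2N-2 .
\end{equation}
We write $L_\inn$ for the total length of the inner edges, $L_\out(F)$ for the total length of the outer edges of $F$, and $L_i$ for the sum of $L_\out(F)$ over the faces with label $i$.

\begin{lemma}[cf.~\cite{Mouk,Epp,MN}]\label{lem:Voronoi}
There are vectors $\c_F\in\R^{2,1}$, with $\c_{F_\infty}=0$, such that every edge between faces $F$ and $G$, co-oriented from $F$ to $G$, has quasi-center $\c_F-\c_G$. In particular, all outer edges of $F$ lie on the single curve $S_F:=\{f_F=0\}$, where $f_F(x):=\scalar{\c_F,x}-\kappa_F$.
\end{lemma}

\begin{proof}
At a vertex, the three cyclically oriented normals sum to zero, and so do the three curvatures. Hence so do the three quasi-centers. The quasi-centers therefore form a closed $1$-cochain on the cell decomposition of the sphere $\HH^2\cup\{\infty\}$ which is dual to $\Sigma$, and such a cochain is exact.
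\end{proof}

\subsection{The isoperimetric inequality and Crofton's formula}

A set of area $a$ and perimeter $P$ in $\HH^2$ satisfies $P^2\ge a^2+4\pi a$, with equality for discs. Hence a disc has $P\le a+2\pi$. For every set we have $a\le\sqrt{P^2+4\pi^2}-2\pi$, and so
\begin{equation}\label{eq:isop}
P-a\ge\frac{4\pi P}{P+2\pi+\sqrt{P^2+4\pi^2}}\ge\frac{2\pi P}{P+2\pi}.
\end{equation}

Let $dg$ be the invariant measure on complete geodesics \cite{Santalo}. For the geodesics which cross a given curve at arclength parameter $t$ and angle $\theta\in(0,\pi)$, counted once for each crossing, it is given by $dg=\sin\theta\,d\theta\,dt$. Thus the integral of the number of crossings is twice the length of the curve. In particular, the geodesics which meet a compact convex set $K$ with nonempty interior have measure $P(K)$.

\section{Pressure estimate}\label{sec:pressure}

In this section $\Omega$ is a minimizer with areas $v$. For a geodesic $g$, let $n(g):=\#(g\cap\Sigma)$.

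\begin{lemma}\label{lem:apriori}
The following bounds hold:
\begin{enumerate}[(1)]
\item $L_\inn\le2\pi k$, and $L_i\ge v_i-2\pi k$ for all $i\ge1$.
\item $\sum_F(P(F)-|F|)\le4\pi k$, where the sum is over the faces with nonzero label.
\item $\int_{\{n\ge3\}}n(g)\,dg\le12\pi k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparison with $k$ disjoint discs gives $A(\Omega)\le\bar v+2\pi k$. The curve $\partial F_\infty$ encloses an area of at least $\bar v$, so its length is at least $\bar v$. Hence $L_\inn\le2\pi k$, and $L_i\ge P(\Omega_i)-L_\inn\ge v_i-2\pi k$. The sum in (2) is at most $A(\Omega)+L_\inn-\bar v\le4\pi k$.

Let $K$ be the convex hull of $\Sigma$, so that $P(K)\ge|K|\ge\bar v$. As $\Sigma$ is connected, every geodesic which meets $K$ meets $\Sigma$. Almost every such geodesic crosses $\Sigma$ transversally and away from the vertices. It then does so at least twice, because both of its ends lie in $F_\infty$. Therefore
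\[
\int(n(g)-2)_+\,dg=2A(\Omega)-2P(K)\le4\pi k,
\]
and (3) follows since $n\le3(n-2)$ for $n\ge3$.
\end{proof}

\begin{prop}\label{prop:pressure}
If $v_i\ge16\pi k$, then $|\kappa_i-1|\le(12\pi k/v_i)^2$.
\end{prop}

\begin{proof}
Note that $L_i\ge v_i/2$ by Lemma \ref{lem:apriori}.

Suppose first that $\kappa_i<1$. Let $g$ be a unit speed geodesic which at time $0$ enters a face $F$ with label $i$ through an outer edge, at angle $\theta$. Since $g(t)=g(0)\cosh t+g'(0)\sinh t$, we have
\[
f_F(g(t))=\kappa_i(\cosh t-1)-\sin\theta\,\sinh t .
\]
If $n(g)=2$, then $g$ leaves $F$ through an outer edge at some time $t>0$, and $f_F(g(t))=0$ by Lemma \ref{lem:Voronoi}. This means that $\sin\theta=\kappa_i\tanh(t/2)$, and so $\sin\theta<\kappa_i$.

Consequently, almost every crossing with $\sin\theta\ge\kappa_+:=\max(\kappa_i,0)$ belongs to a geodesic with $n(g)\ge3$. These crossings have measure $2L_i\sqrt{1-\kappa_+^2}$, and Lemma \ref{lem:apriori}(3) yields
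\[
\sqrt{1-\kappa_+^2}\le\frac{12\pi k}{v_i}<1.
\]
Hence $\kappa_i>0$, and $1-\kappa_i\le1-\kappa_i^2\le(12\pi k/v_i)^2$.

Suppose now that $\kappa_i>1$, and let $s_i=\sqrt{\kappa_i^2-1}$. By Lemma \ref{lem:Voronoi}, every face $F$ with label $i$ has $L_\out(F)\le2\pi/s_i$. The right-hand side of (\ref{eq:isop}) is increasing in $P$, so
\[
P(F)-|F|\ge\frac{2\pi L_\out(F)}{L_\out(F)+2\pi}\ge\frac{s_i}{1+s_i}L_\out(F).
\]
Summing over these faces and using Lemma \ref{lem:apriori}(2), we get $s_i/(1+s_i)\le8\pi k/v_i\le1/2$. Thus $s_i\le16\pi k/v_i$, and $\kappa_i-1\le s_i^2/2\le(12\pi k/v_i)^2$.
\end{proof}

\begin{corollary}\label{cor:Lip}
Let $V\ge32\pi k$ and $\eps:=(24\pi k/V)^2$. Then for all $u,w\in[V/2,\infty)^k$,
\[
\big|I(w)-I(u)-(\bar w-\bar u)\big|\le\eps\sum_i|w_i-u_i| .
\]
\end{corollary}

\begin{proof}
The function $t\mapsto I(u+t(w-u))$ is continuous on $[0,1]$. By (\ref{eq:support}) and Proposition \ref{prop:pressure}, its upper right derivative is everywhere at most $\bar w-\bar u+\eps\sum_i|w_i-u_i|$. This gives one inequality, and exchanging $u$ and $w$ gives the other.
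\end{proof}

\section{All faces are large}\label{sec:faces}

From now on $V=\min_iv_i\ge C_0k^2$, where $C_0$ is a sufficiently large universal constant, and
\[
\eps=(24\pi k/V)^2\le\frac{(24\pi)^2}{C_0^2k^2}.
\]

\begin{prop}\label{prop:faces}
A minimizer with areas $v$ has no empty chambers. It has at most $4k$ bounded faces, and each of them satisfies $L_\out(F)\ge C_0k$.
\end{prop}

\begin{proof}
Suppose there were an empty chamber, of area $a$. Give it the label $j$ of an adjacent bubble. This shortens the cluster, and so $I(v+ae_j)<I(v)$, contradicting Corollary \ref{cor:Lip}.

Let $F$ be a face with label $i\geq1$ and area $a$. Suppose that $a\le v_i/2$. For $j\notin\{0,i\}$, let $L(F,j)$ be the length of $\partial F\cap\partial\Omega_j$. Changing the label of $F$ to $j$, or to $0$, gives respectively
\[
I(v-ae_i+ae_j)\le I(v)-L(F,j),\qquad I(v-ae_i)\le I(v)-L_\out(F).
\]
By Corollary \ref{cor:Lip}, $L(F,j)\le2\eps a$ and $L_\out(F)\le(1+\eps)a$. Summing, we obtain $P(F)-a\le2k\eps a\le2k\eps P(F)$, and then (\ref{eq:isop}) implies
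\[
P(F)\ge\frac{\pi}{k\eps}-2\pi\ge\frac{C_0^2k}{576\pi}-2\pi .
\]
If instead $a>v_i/2$, then $P(F)\ge V/2\ge\frac32C_0k$. In both cases $L_\out(F)\ge P(F)-2\pi k\ge C_0k$ when $C_0$ is large.

Finally, (\ref{eq:isop}) now gives $P(F)-|F|\ge\pi$ for every bounded face, so there are at most $4k$ of them by Lemma \ref{lem:apriori}(2).
\end{proof}

\section{Geometry at a vertex}\label{sec:vertex}

\subsection{Admissible pairs and triples}

Let $\delta_0>0$ be a small universal constant.

\begin{definition}[Admissible family]
A family of two or three pairs $(\c_i,\kappa_i)\in\R^{2,1}\times\R$ is admissible if $|\kappa_i-1|<\delta_0$,
\begin{equation}\label{eq:Gram}
\scalar{\c_i,\c_i}=1-\kappa_i^2,\qquad\scalar{\c_i,\c_j}=\tfrac12-\kappa_i\kappa_j\quad(i\ne j),
\end{equation}
and the timelike vectors $\c_i+\c_j$ are past-directed. We set $f_i(x):=\scalar{\c_i,x}-\kappa_i$ and $S_i:=\{f_i=0\}$.
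\end{definition}

When all $\kappa_i$ equal $1$, the Gram matrix (\ref{eq:Gram}) is non-degenerate and Lorentzian. Hence for small $\delta_0$, an admissible family with given pressures exists, is unique up to an isometry of $\HH^2$, and can be chosen to depend analytically on the pressures.

An admissible pair determines the following objects.
\begin{itemize}
\item The \emph{axis} $\Lambda_{ij}:=\HH^2\cap\mathrm{span}(\c_i,\c_j)$. It is a geodesic, and the reflection in it preserves $f_i$ and $f_j$.
\item The \emph{wall} $W_{ij}:=\{f_i=f_j\}$, a non-closed curve of curvature $\kappa_i-\kappa_j$. As $\c_i-\c_j$ is spacelike, $f_i-f_j$ is strictly monotone on the axis. The wall crosses the axis once, orthogonally, at a point which we call its \emph{midpoint}.
\item The \emph{foot} of $j$ on $S_i$. When $\kappa_i=\kappa_j=1$ this is the unique point of $S_i\cap\Lambda_{ij}$. The intersection there is transversal, and for nearby pressures the foot is the nearby point of intersection.
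\item Two points at which $f_i=f_j=0$, exchanged by the reflection.
\end{itemize}
The \emph{outer model} is the partition of $\HH^2$ according to the smallest of $0,f_i,f_j$. Its vertex $p$ is either one of the last two points.

The \emph{inner model} of an admissible triple is the partition according to the smallest of $f_i,f_j,f_l$. The vectors $\c_i-\c_j$ and $\c_i-\c_l$ span a spacelike plane. So the equations $f_i=f_j=f_l$ define a timelike line in $\R^{2,1}$, which meets $\HH^2$ at exactly one point $p$, the vertex of the model.

In both models, (\ref{eq:Gram}) says that the gradients of the pairwise differences of the three functions are unit vectors at $p$, so the three edges meet there at $120^\circ$. We attach two kinds of numbers to the vertex.
\begin{itemize}
\item For an edge $e\subset W_{ij}$ at $p$, let $h(p,e)$ be the signed arclength along $W_{ij}$ from the midpoint to $p$. The positive direction is the one in which $e$ runs into $p$.
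\item For a bubble $i$ at $p$, orient its boundary and $S_i$ so that the bubble and $\{f_i<0\}$, respectively, lie on the left. Each of the two edges of the bubble at $p$ marks a point of $S_i$. An edge in $W_{ij}$ marks the foot of $j$, and an edge in $S_i$ marks $p$ itself. Let $\eta(p,i)$ be the signed arclength along $S_i$ from the mark of the incoming edge to that of the outgoing edge. If $S_i$ is closed, we take the value which depends continuously on the pressures.
\end{itemize}
These numbers are invariant under all isometries. They are therefore universal analytic functions of the two or three pressures at $p$.

\begin{lemma}\label{lem:values}
When all pressures equal $1$,
\[
(h,\eta)=\big(\log(2+\sqrt3),\sqrt3\big)\ \text{ in the outer model},\qquad(h,\eta)=\big(\tfrac12\log3,2\big)\ \text{ in the inner model}.
\]
In particular, $h>0$ and $1<\eta<3$ for all admissible families, if $\delta_0$ is small.
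\end{lemma}

\begin{proof}
In the upper half-plane $\{(x,y):y>0\}$, an admissible triple is given by
\[
f_i=\frac1y-1,\qquad f_j=\frac{x^2+y^2}{4y}-1,\qquad f_l=\frac{(x-2)^2+y^2}{4y}-1 .
\]
Then $S_i=\{y=1\}$, oriented by increasing $x$, and the feet of $j$ and $l$ on it are $(0,1)$ and $(2,1)$. The wall $W_{ij}$ is the geodesic $x^2+y^2=4$, with midpoint $(0,2)$. A point of it at height $y$ lies at distance $\cosh^{-1}(2/y)$ from the midpoint. The outer vertices of the pair $i,j$ are $(\pm\sqrt3,1)$, and the inner vertex is $(1,\sqrt3)$. In each case the edge in $W_{ij}$ runs into the vertex from the side of the midpoint. The asserted values follow.
\end{proof}

\subsection{Vertices of an equilibrium cluster}

\begin{lemma}\label{lem:local}
Let $\Omega$ be an equilibrium cluster in which every bounded face $F$ has an outer edge and satisfies $|\kappa_F-1|<\delta_0$. Then at each vertex $p$, the pairs $(\c_F,\kappa_F)$ of the adjacent bounded faces form an admissible family, and near $p$ the cluster coincides with the corresponding model. Moreover:
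\begin{enumerate}[(1)]
\item An inner edge $e$ with endpoints $p,q$ has length $h(p,e)+h(q,e)$.
\item If $F$ has exactly one outer edge, then $\kappa_F>1$. If in addition $\sum_{p\in\partial F}\eta(p,F)$ is smaller than the length $2\pi/s_F$ of $S_F$, then
\[
L_\out(F)=\frac{2\pi}{s_F}-\sum_{p\in\partial F}\eta(p,F).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Voronoi}, $\scalar{\c_F,\c_F}=1-\kappa_F^2$ for every bounded face, and $\scalar{\c_F-\c_G,\c_F-\c_G}=1-(\kappa_F-\kappa_G)^2$ for adjacent faces. This is (\ref{eq:Gram}).

Next we check the time orientation of the vector $\c_F+\c_G$ associated with an inner edge. At an outer vertex $p$ we have $\scalar{\c_F+\c_G,p}=\kappa_F+\kappa_G>0$, so this vector is past-directed. At an inner vertex, the three vectors in question have pairwise inner products $-3/2+O(\delta_0)$, so they have the same time orientation. Since $\Sigma$ is connected, every inner edge is joined to an outer vertex by a path of inner edges. Thus all of the families are admissible.

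An edge between $F$ and $G$ lies in $\{f_F=f_G\}$, and the gradient of $f_F-f_G$ is its normal pointing into $G$. Together with the $120^\circ$ condition, this identifies the cluster near $p$ with the model.

The wall containing $e$ is not closed, and $e$ runs into its two endpoints in opposite directions. This gives (1).

For (2), let the outer edge run from $p'$ to $p$. Follow $\partial F$ from $p$ back to $p'$ along the inner edges. The foot marked by an inner edge is the same at both of its endpoints. Hence $p'$ is reached from $p$ by moving along $S_F$ in the positive direction through the distance $H:=\sum_{q\in\partial F}\eta(q,F)>0$. On the other hand, $p$ is reached from $p'$ by moving in the same direction through the distance $L_\out(F)$. So $S_F$ is closed, which means $\kappa_F>1$, and $H+L_\out(F)$ is a positive multiple of its length. If $H<2\pi/s_F$, then both summands are smaller than that length, and the multiple is $1$.
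\end{proof}

\section{Polygonal clusters}\label{sec:polygonal}

\subsection{Construction}

Let $c_0>0$ be a small universal constant, chosen after $\delta_0$ and before $C_0$, and set
\[
\K:=(1,1+c_0/k^2)^k .
\]
For $\kappa\in\K$ we have $s_i=\sqrt{\kappa_i^2-1}\le2\sqrt{c_0}/k$.

An equilibrium cluster is said to have \emph{type $\T$} if its bounded faces are its $k$ bubbles, each has exactly one outer edge, and its inner edges form the tree dual to $\T$. The tree has one edge for each side and each diagonal of $\T$, and one inner vertex for each triangle.

\begin{prop}\label{prop:construct}
For every triangulation $\T$ and every $\kappa\in\K$, there is an equilibrium cluster of type $\T$ with pressures $\kappa$. It is unique up to isometry.
\end{prop}

\begin{proof}
For each triangle $ijl$ of $\T$, take the admissible triple with pressures $\kappa_i,\kappa_j,\kappa_l$. The curves $S_i$ bound discs $D_i$, with centers $x_i=-\c_i/s_i$ and radii $R_i$, and
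\begin{equation}\label{eq:dist}
\cosh d(x_i,x_j)=\frac{\kappa_i\kappa_j-\frac12}{s_is_j}>\frac{\kappa_j}{s_j}=\cosh R_j .
\end{equation}
The feet of $j$ and $l$ on $S_i$ lie on the rays from $x_i$ towards $x_j$ and $x_l$. So the geodesic triangle $x_ix_jx_l$ has angle $s_i\eta\le3s_i$ at $x_i$.

The side lengths (\ref{eq:dist}) depend only on the two pressures involved, so these triangles can be glued according to $\T$. The total angle at $x_i$ is at most $3ks_i<\pi$. Attaching the triangles one at a time, we therefore obtain at each stage an embedded convex polygon. Call the last one $\Pi$.

The plane is the union of the triangles of $\Pi$, a half-strip over each side of $\Pi$ bounded by the perpendiculars at its endpoints, and a sector at each vertex. We define the cluster as follows:
\begin{itemize}
\item in the triangle $x_ix_jx_l$, by the smallest of $f_i,f_j,f_l$;
\item in the half-strip over $x_ix_j$, by the smallest of $0,f_i,f_j$;
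\item in the sector at $x_i$, by the smaller of $0,f_i$.
\end{itemize}
It remains to see that these pieces fit together.

Consider a triangle $x_ix_jx_l$. By (\ref{eq:Gram}), the orthogonal projection of $\c_l$ onto $\mathrm{span}(\c_i,\c_j)$ is $(1+O(\delta_0))\c_i+(1+O(\delta_0))\c_j$. Let $x\in\Lambda_{ij}$, and put $a=\scalar{\c_i,x}$ and $b=\scalar{\c_j,x}$. Both are positive, and we may assume $a\le b$. Since $\c_i+\c_j$ is timelike of length $1+O(\delta_0)$, we have $b\ge\frac12-O(\delta_0)$. Hence
\[
f_l(x)-f_i(x)\ge(1-O(\delta_0))\,b-O(\delta_0)>0 .
\]
Thus the label $l$ does not appear on the side $x_ix_j$, and this side is divided between $i$ and $j$ at the midpoint of $W_{ij}$. The three edges of the inner model are unbounded curves issuing from its vertex. They pass through the three midpoints because $h>0$, and by what was just shown they meet the boundary of the triangle nowhere else. So the vertex lies inside the triangle, and is joined there to the three midpoints.

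Consider now a side $x_ix_j$ of $\Pi$. At the midpoint of $W_{ij}$ we have $f_i=f_j=-\frac12+O(\delta_0)$. So this side is covered by $D_i\cup D_j$, and it is divided in the same way from the half-strip as from the triangle. By (\ref{eq:dist}), $D_j$ does not meet the perpendicular at $x_i$, and $D_i$ does not meet the one at $x_j$. Hence the half-strip fits the two adjacent sectors. It also contains half of the convex set $D_i\cap D_j$, and with it exactly one outer vertex. We have obtained an equilibrium cluster of type $\T$.

For uniqueness, Lemma \ref{lem:local} applies to any such cluster. The triple at one inner vertex is determined up to isometry. If $q$ is an inner vertex adjacent to $p$ along $W_{ij}$, then the triple at $q$ is determined by $\c_i,\c_j$ up to reflection in $\Lambda_{ij}$. Since $h>0$, the points $p$ and $q$ lie on opposite sides of $\Lambda_{ij}$, which removes the ambiguity. Proceeding along the tree, we determine all $\c_i$ and all vertices, and hence all edges.
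\end{proof}

\subsection{Areas and perimeter}

Fix $\T$, and let $v_i(\kappa)$ and $A(\kappa)$ be the areas and perimeter of the cluster of Proposition \ref{prop:construct}. Denote by $L_{ij}$ the length of the edge between $i$ and $j$, or $0$ if there is none. The bubble $i$ has $2$ outer and $d_i-1$ inner vertices. By Lemma \ref{lem:local} and the Gauss--Bonnet formula,
\begin{equation}\label{eq:area}
v_i(\kappa)=\kappa_i\Big(\frac{2\pi}{s_i}-\sum_{p\in\partial\Omega_i}\eta(p,i)\Big)+\sum_{j}(\kappa_i-\kappa_j)L_{ij}+(d_i+1)\frac\pi3-2\pi .
\end{equation}
Set $J(\kappa):=A(\kappa)-\kappa\cdot v(\kappa)$. By (\ref{eq:firstvar}), $\nabla J=-v(\kappa)$.

\begin{lemma}\label{lem:J}
On $\K$ we have
\[
J(\kappa)=E_k+\sum_i\gamma_i(\kappa_i-1)-2\pi\sum_is_i+\rho(\kappa),
\]
where, with $\tau:=\max_i(\kappa_i-1)$,
\[
|\rho|\le Ck\tau^2,\qquad|\partial_i\rho|\le Ck\tau,\qquad\|\nabla^2\rho\|\le Ck .
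\]
The restriction of $\rho$ to the diagonal $\kappa_1=\ldots=\kappa_k$ does not depend on $\T$.
\end{lemma}

\begin{proof}
By (\ref{eq:area}) and Lemma \ref{lem:local}, $J=2\pi\sum_i(\kappa_i-s_i)+\Phi$. Here $\Phi=\sum_p\varphi_p$ is a sum over the vertices, with
\[
\varphi_p:=\sum_{e}\big(1-(\kappa_i-\kappa_j)^2\big)h(p,e)+\sum_{i}\Big((\kappa_i^2-1)\,\eta(p,i)-\frac\pi3\kappa_i\Big).
\]
The first sum is over the inner edges $e\subset W_{ij}$ at $p$, and the second over the bubbles at $p$. Thus $\varphi_p$ is one of two universal functions, analytic near $\one=(1,\ldots,1)$, of the pressures at $p$.

There are $k$ outer and $k-2$ inner vertices. By Lemma \ref{lem:values},
\[
2\pi k+\Phi(\one)=2\pi k+k\Big(\log(2+\sqrt3)-\frac{2\pi}3\Big)+(k-2)\Big(\frac32\log3-\pi\Big)=E_k .
\]
Comparing $\partial_iJ=-v_i(\kappa)$ with (\ref{eq:area}) and letting $\kappa\to\one$, we get
\[
2\pi+\partial_i\Phi(\one)=2\pi+2\sqrt3+2(d_i-1)-(d_i+1)\frac\pi3=\gamma_i .
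\]
So $\rho$ is the sum of the remainders in the first-order Taylor expansions at $\one$ of the $2k-2$ functions $\varphi_p$, and all of the assertions follow.
\end{proof}

In particular, when $c_0$ is small,
\begin{equation}\label{eq:area2}
\Big|v_i(\kappa)+\gamma_i-\frac{2\pi\kappa_i}{s_i}\Big|\le1\qquad\forall\kappa\in\K .
\end{equation}

\begin{prop}\label{prop:IT}
If $V=\min_iv_i\ge C_0k^2$, there is exactly one $\kappa\in\K$ with $v(\kappa)=v$. Denote the corresponding cluster by $\Omega(\T,v)$ and its perimeter by $I_\T(v)$. Then $I_\T$ is concave on $[C_0k^2,\infty)^k$ and satisfies (\ref{eq:IT}).
\end{prop}

\begin{proof}
We have $\nabla^2J=\mathrm{diag}(2\pi/s_i^3)+\nabla^2\rho$, which is positive definite on $\K$ when $c_0$ is small. So $J(\kappa)+\kappa\cdot v$ is strictly convex, and it extends continuously to $\overline\K$. Its $i$-th partial derivative is $v_i-v_i(\kappa)$. By (\ref{eq:area2}), this tends to $-\infty$ as $\kappa_i\to1$, and is positive near $\kappa_i=1+c_0/k^2$ when $C_0$ is large. Hence there is a unique critical point $\kappa^*\in\K$, and
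\[
I_\T(v)=\min_{\kappa\in\K}\big(J(\kappa)+\kappa\cdot v\big).
\]
As a minimum of affine functions of $v$, $I_\T$ is concave.

Put $w_i:=v_i+\gamma_i$ and $\psi(w):=\sqrt{w^2-4\pi^2}$. The function $w_i\kappa_i-2\pi s_i$ of $\kappa_i$ attains its minimum $\psi(w_i)$ at $\kappa_i^0:=w_i/\psi(w_i)$, and $\kappa^0\in\K$. Evaluating $J(\kappa)+\kappa\cdot v$ at $\kappa^*$ and at $\kappa^0$, we find
\begin{equation}\label{eq:sandwich}
\rho(\kappa^*)\le I_\T(v)-E_k-\sum_i\big(\psi(w_i)-\gamma_i\big)\le\rho(\kappa^0).
\end{equation}
Both $\kappa^0_i-1$ and, by (\ref{eq:area2}), $\kappa_i^*-1$ are $O(V^{-2})$. So (\ref{eq:IT}) follows from Lemma \ref{lem:J}.
\end{proof}

\section{Minimizers are polygonal}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega$ be a minimizer with areas $v$, and let $N$ be the number of its bounded faces. By Proposition \ref{prop:faces}, there are no empty chambers, $k\le N\le4k$, and every bounded face has an outer edge, so that $n_\out\ge N$. By Proposition \ref{prop:pressure}, all pressures are within $\eps<\delta_0$ of $1$. Hence Lemma \ref{lem:local} applies.

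The Jordan domain bounded by $\partial F_\infty$ has area $\bar v$, and interior angle $4\pi/3$ at each outer vertex. The Gauss--Bonnet formula gives $\sum_F\kappa_FL_\out(F)=\bar v+2\pi+n_\out\pi/3$, that is,
\begin{equation}\label{eq:GB}
A(\Omega)=\bar v+2\pi+\frac\pi3n_\out+L_\inn-\sum_F(\kappa_F-1)L_\out(F).
\end{equation}
If $\kappa_F>1$, then $s_F\le2\pi/L_\out(F)$, and so
\[
(\kappa_F-1)L_\out(F)\le\frac{s_F^2}2L_\out(F)\le\frac{2\pi^2}{L_\out(F)}\le\frac{2\pi^2}{C_0k}.
\]
The last sum in (\ref{eq:GB}) is therefore at most $8\pi^2/C_0$. By Lemmas \ref{lem:values} and \ref{lem:local}(1),
\[
L_\inn=n_\out\log(2+\sqrt3)+n_\inn\cdot\frac32\log3+O(k\eps).
\]
Using (\ref{eq:Euler}), we conclude that
\begin{align*}
A(\Omega)-\bar v&\ge2\pi+\alpha\,n_\out+\beta\,n_\inn-C/C_0\\
&=E_k+(\alpha+\beta)(N-k)+(\alpha-\beta)(n_\out-N)-C/C_0 .
\end{align*}

On the other hand, comparison with any polygonal cluster gives $A(\Omega)-\bar v\le E_k+C/C_0$, by Proposition \ref{prop:IT}. The integers $N-k$ and $n_\out-N$ are non-negative, and $\alpha-\beta>0.7$. For large $C_0$, both integers must vanish.

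Thus each bubble is a single face with a single outer edge. The inner edges contain no cycle, since a cycle would enclose a face without outer edges. They form a forest with $k$ leaves and, by (\ref{eq:Euler}), $k-2$ trivalent vertices, and such a forest is a tree. A trivalent tree embedded in a disc with its $k$ leaves on the boundary is dual to a triangulation $\T$ of a $k$-gon. So $\Omega$ has type $\T$.

By Lemma \ref{lem:local}(2), $\kappa_i>1$ for all $i$. Moreover $s_i\le2\pi/L_i\le4\pi/V$, so $\kappa\in\K$. The uniqueness assertions of Propositions \ref{prop:construct} and \ref{prop:IT} show that $\Omega$ is isometric to $\Omega(\T,v)$. The remaining assertions of the theorem are contained in Proposition \ref{prop:IT}.
\end{proof}

When the areas are only of order $k$, it can pay to hide a bubble from the exterior.

\begin{prop}\label{prop:wheel}
For every large $k$ there is a vector $v$ with $\min_iv_i=(k-7)\pi/3$ and
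\[
I(v)\le\bar v+E_k-(\alpha-\beta)+O(1/k),
\]
in which all other entries are as large as we please. In particular, (\ref{eq:I}) fails for such $v$.
\end{prop}

\begin{proof}
Let $m=k-1$. The first bubble is the regular $m$-gon with center $o$ and angles $120^\circ$. Its area is $(m-6)\pi/3$. Its side $\ell$ and circumradius $r_0$ satisfy
\[
\cosh\frac\ell2=\frac2{\sqrt3}\cos\frac\pi m,\qquad\cosh r_0=\frac1{\sqrt3}\cot\frac\pi m .
\]
The rays from $o$ through its vertices divide the plane into $m$ sectors. Given $\kappa>1$, center a disc of boundary curvature $\kappa$ on the bisector of each sector, at the distance $D$ from $o$ for which $s\sinh D=w:=1/(2\sin\frac\pi m)$. Consecutive discs then satisfy (\ref{eq:Gram}). Their circles cross on the ray between them, and the far crossing is at a distance $r$ from $o$. The other $m$ bubbles are the parts of the sectors which lie between the polygon and the far arcs of these circles.

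As $\kappa\to1$, the areas of these bubbles tend to infinity, and $r$ tends to the larger root of $w(\cosh r-\cos\frac\pi m\sinh r)=1$. This root is given by $e^r=(2+\sqrt3)\cot\frac\pi{2m}$. Hence for $\kappa$ close to $1$,
\[
\ell\le\log3,\qquad r-r_0=\log(2+\sqrt3)+\tfrac12\log3+O(m^{-2}).
\]
Formula (\ref{eq:GB}) applies to this cluster, with $n_\out=m$ and $L_\inn=m(\ell+r-r_0)$. It gives $A-\bar v\le2\pi+m(\alpha+\beta)+O(1/m)$, which is the assertion.
\end{proof}

\section{Equal areas}\label{sec:equal}

\begin{lemma}\label{lem:degrees}
A fan has $\sum_id_i^2=k^2+7k-18$. If $k\ge7$, every other triangulation satisfies
\[
\sum_id_i^2\le k^2+7k-18-2(k-6).
\]
\end{lemma}

\begin{proof}
The degrees in a fan are $k-1$, twice $2$, and $k-3$ times $3$. This gives the first assertion.

Let $t_i=d_i-1$ be the number of triangles at the vertex $i$. The sum $\sum_i\binom{t_i}2$ counts the pairs of triangles with a common vertex, with the $k-3$ pairs that share a diagonal counted twice. As $\sum_id_i=4k-6$ is fixed, and any two triangles of a fan share a vertex, it follows that
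\[
\sum_id_i^2=k^2+7k-18-2m,
\]
where $m$ is the number of pairs of triangles with no common vertex.

Suppose that $\T$ is not a fan, and that $t_u\ge4$ for some vertex $u$. There are $k-2-t_u\ge1$ triangles which do not contain $u$. Each of them contains at most two neighbors of $u$, and if it contains two, they are consecutive around $u$. So it meets at most three of the triangles at $u$. Hence
\[
m\ge(k-2-t_u)(t_u-3)\ge k-6,
\]
since the two factors are positive integers with sum $k-5$.

Otherwise all degrees lie in $\{2,3,4\}$, so $d_i^2\le6d_i-8$. In this case
\[
\sum_id_i^2\le16k-36=k^2+7k-18-(k-3)(k-6),
\]
and the assertion follows as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
Let $v=(a,\ldots,a)$. By Theorem \ref{thm:main}, it suffices to minimize $I_\T(v)$ over $\T$. For $k\le5$ every triangulation is a fan, and there is nothing to prove.

Write $v_i+\gamma_i=w+bd_i$, where $b:=2-\pi/3>0$ and $w=a+O(1)$ does not depend on $i$ or $\T$. Recall that $\psi(w)=\sqrt{w^2-4\pi^2}$, so that
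\[
\psi''(w)=-\frac{4\pi^2}{a^3}\big(1+O(1/a)\big),\qquad\psi'''(w)=\frac{12\pi^2}{a^4}\big(1+O(1/a)\big).
\]
Since $\sum_id_i=4k-6$ and $\sum_id_i^3\le4k^3$, Taylor's formula and (\ref{eq:IT}) give
\begin{equation}\label{eq:Taylor}
I_\T(v)=B(k,a)+\frac{b^2}2\psi''(w)\sum_id_i^2+O(k^3/a^4),
\end{equation}
where $B(k,a)$ does not depend on $\T$.

Let $k\ge7$. By Lemma \ref{lem:degrees}, the perimeter of any non-fan exceeds that of the fan by at least $ck/a^3-Ck^3/a^4$. This is positive when $a\ge C_1k^2$ and $C_1$ is large.

Finally, let $k=6$. Up to symmetry the hexagon has three triangulations:
\[
\begin{array}{lccc}
&\text{degrees}&\sum_i d_i^2&\sum_i d_i^3\\[2pt]
\text{fan}&5,3,3,3,2,2&60&222\\
\text{sun}&4,4,4,2,2,2&60&216\\
\text{zigzag}&4,4,3,3,2,2&58&198
\end{array}
\]
The zigzag is excluded by (\ref{eq:Taylor}). To compare the other two, we return to (\ref{eq:sandwich}). By (\ref{eq:area2}), all entries of $\kappa^*$, like those of $\kappa^0$, equal $\bar\kappa+O(a^{-3})$, where $\bar\kappa:=1+2\pi^2/a^2$. By Lemma \ref{lem:J}, both $\rho(\kappa^*)$ and $\rho(\kappa^0)$ are then equal to $\rho(\bar\kappa\one)+O(a^{-5})$, and $\rho(\bar\kappa\one)$ does not depend on $\T$. Expanding $\psi$ to third order, we obtain
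\[
I_{\mathrm{sun}}(v)-I_{\mathrm{fan}}(v)=\frac{b^3}6\psi'''(w)\,(216-222)+O(a^{-5})=-\frac{12\pi^2b^3}{a^4}+O(a^{-5}),
\]
which is negative for large $a$. This completes the proof.
\end{proof}

\end{document}
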